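\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand\bR{{\mathbb R}}
\newcommand\bP{{\mathbb P}}
\newcommand\bE{{\mathbb E}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cI{{\mathcal I}}
\newcommand\cM{{\mathcal M}}
\newcommand\cX{{\mathcal X}}
\newcommand\fn{{\mathfrak n}}
\newcommand\rd{{\mathrm d}}
\newcommand\bfP{{\mathbf P}}
\newcommand\bfE{{\mathbf E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title{Diffusion of a classical particle in a smooth random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

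\begin{abstract}
We consider Newton's equation in a bounded, smooth, static random potential on the plane. The potential is a stationary ergodic array of separated radial wells with finite horizon. At every sufficiently small positive energy, and for almost every potential, we prove that the orbits not confined to one well converge under diffusive scaling to a nondegenerate Brownian motion. The coupling and the density stay fixed, and no mixing of the medium is assumed. The proof extracts exact regeneration times from near-circular motion inside the wells.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the equation $\ddot q=-\nabla V_\omega(q)$ in the plane, where $V_\omega$ is a bounded, smooth, time-independent random potential. Once the potential and the initial condition have been drawn, the motion is deterministic. A long-standing question is whether it can nevertheless be shown to diffuse without sending a parameter of the medium to zero. We prove a quenched invariance principle for potentials made of attractive radial wells with random positions and depths. The class includes alloy-type and random displacement models. The energy is small but fixed. It exceeds $\sup V_\omega$, so no part of the plane is forbidden. The assumptions are stated in the next section. They exclude overlapping wells and Gaussian fields, and our argument is specific to dimension two.

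\medskip
Earlier derivations of diffusion in smooth static random potentials pass through a kinetic limit, either weak coupling \cite{KP,DGL,KR} or low density \cite{Spohn}. For hard spheres, Lutsko and T\'oth \cite{LT} go beyond the kinetic time scale, still with vanishing volume fraction. Motion in a fixed random potential was studied by Knauf and Schumacher \cite{KS}. They raise the expectation of diffusion, and they prove that motion in a bounded smooth potential cannot be uniformly hyperbolic. For periodic media, diffusion is known for hard scatterers \cite{BS} and Coulomb singularities \cite{Knauf}; see also \cite{BT} for soft scatterers that are not smooth at their boundary. For aperiodic hard scatterers we refer to \cite{AL,CL,DeLi}. The work closest to our model is that of Donnay and Liverani \cite{DoLi}, who found smooth radial potentials on the torus with ergodic flow. We know of no earlier proof of a nondegenerate Brownian limit in a fixed bounded smooth random potential.

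\medskip
The proof has three steps. First, a deep well carries an unstable circular orbit and satisfies a cone condition of the type used in \cite{DoLi}. Its expansion is unbounded, but its distortion is controlled by its expansion. Second, a particle that winds many times near such an orbit nearly forgets its past. We turn this into exact regeneration, in a way that respects time reversal. Reducing a deterministic walk to a random one was proposed by Aimino and Liverani \cite{AL}, who obtain walks with decaying memory for expanding local dynamics. To remove the memory we use a random-cluster expansion, as in \cite{Berbee,OV}. Third, the resulting Markov chain is not reversible, but time reversal gives it a sector condition in the sense of \cite{Varadhan}; compare the persistent walks of \cite{Toth}. We then use the corrector method \cite{KV} and adapt a planar argument of Berger and Biskup \cite{BB}.

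\bigskip
\noindent{\it Structure of the paper.} Section~\ref{sec:prelim} defines the model, and Section~\ref{sec:results} states one theorem for each of the three steps. Sections~\ref{sec:well}--\ref{sec:IP} contain their proofs.

\section{Preliminaries}\label{sec:prelim}

Fix a profile $w$ which is positive on $[0,1)$ and zero on $[1,\infty)$, and for which $q\mapsto w(|q|)$ is $C^\infty$ on $\bR^2$. Fix also $\delta\in(0,\frac12]$, $L\ge1$ and $m_*\ge1$. A configuration $\omega$ consists of a set $\cX\subset\bR^2$ of centers and of depths $m_x\in[1,m_*]$, $x\in\cX$. Its potential is
\[
V_\omega(q)=-\sum_{x\in\cX}m_x\,w(|q-x|).
\]
The configuration is random, with law $\bP$.

\bigskip
\noindent{\bf Standing assumption.} {\it The profile satisfies
\begin{equation}\label{eq:edge}
\lim_{r\uparrow1}\frac{-w'(r)}{w(r)}=\infty
\quad\text{and}\quad
\liminf_{r\uparrow1}\frac{w(r)w''(r)}{w'(r)^2}>0 .
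\end{equation}
The law $\bP$ is invariant and ergodic under translations of $\bR^2$. Almost surely, distinct centers are at least $2+\delta$ apart, and every straight segment of length $L$ comes within distance $1-\delta$ of a center.}

\bigskip
The usual bump $w(r)=\exp(-1/(1-r^2))$ satisfies \eqref{eq:edge}. For an example of $\bP$, take a triangular lattice of spacing $2.1$, shifted uniformly at random. Give its points i.i.d.\ depths and i.i.d.\ displacements of size at most $0.01$. Then $\delta=0.05$ works.

\medskip
Fix an energy $E>0$. Orbits with $\frac12|\dot q|^2+V_\omega(q)=E$ are geodesics of the metric $\fn^2|\rd q|^2$, where $\fn^2=1-V_\omega/E$. We call them \emph{rays}, and their \emph{length} $l$ is measured in this metric. Length and physical time are comparable. In the well at $x$ we have $\fn^2=1+\lambda w$ with $\lambda=m_x/E$.

Put $R=1+\delta/4$, and let $D_x$ be the open disc of radius $R$ about $x$. Let $Q$ be the complement of these discs. A ray alternates between \emph{passages} through discs and straight \emph{flights} in $Q$, whose lengths lie in $[\delta/2,L]$. We denote by $\cM_\omega$ the set of points of the energy surface whose orbit meets $Q$. Every other orbit stays in one well forever.

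Write $e(\vp)=(\cos\vp,\sin\vp)$ and $e^\perp(\vp)=e(\vp+\frac\pi2)$. The line through $q$ with direction $\vp$ has \emph{impact parameter} $b=(q-x)\cdot e^\perp(\vp)$ relative to $x$. Its chord in $D_x$ has half-length
\[
h=h(b)=\sqrt{R^2-b^2}.
\]
By rotational symmetry, a passage acts on lines by
\[
(\vp,b)\mapsto(\vp+\theta(b),b),
\]
where the deflection $\theta$ depends on $\lambda$. Liouville measure induces the \emph{flux} $\rd b\,\rd\vp$ on lines. The flux is preserved by the flow and by time reversal.

\medskip
A \emph{state} is a pair $a=(x,\sigma)\in\cA=\cX\times\{\pm1\}$. We write $x(a)=x$ and $\bar a=(x,-\sigma)$. Distances between states are those between their centers. A measurable function of $\omega$ and of one or more states is \emph{covariant} if it is unchanged when all arguments are translated together. For such functions put
\[
\langle f\rangle=\bE\sum_{a:\,x(a)\in[0,1)^2}f(\omega,a).
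\]
Stationarity gives the mass transport identity $\langle\sum_{a'}G(a,a')\rangle=\langle\sum_{a'}G(a',a)\rangle$.

Positive constants $c,C$ may depend on $w,\delta,L,m_*,E$, but not on $\omega$. We write $A\asymp B$ if $cB\le A\le CB$.

\section{Results}\label{sec:results}

We begin with a single well.

\begin{thm}\label{thm:well}
There is $\lambda_0=\lambda_0(w,\delta)$ such that for each $\lambda\ge\lambda_0$ there is $b_\lambda\in(0,1)$ with the following properties. An entering ray leaves the well if and only if $|b|\ne b_\lambda$. The deflection has a real determination which is odd, smooth off $\pm b_\lambda$, and zero for $|b|\ge1$. It satisfies
\begin{equation}\label{eq:cone}
\theta'(b)>0\quad\text{if }b_\lambda<|b|<1,
\qquad
\theta'(b)\le-2/h(b)\quad\text{if }|b|<b_\lambda .
\end{equation}
Moreover, for $|b|\le R$ and $d=\bigl||b|-b_\lambda\bigr|>0$,
\begin{equation}\label{eq:sing}
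1+|\theta'(b)|\asymp d^{-1},\qquad|\theta''(b)|\le Cd^{-2},
\end{equation}
and the passage has length at most $C\log(3/d)$. The constants are uniform for $\lambda$ in compact sets.
\end{thm}

In particular, $\theta(b)\to-\infty$ as $b\downarrow b_\lambda$, and a bound on $|\theta|$ gives a lower bound on $d$. From now on we assume
\[
0<E\le1/\lambda_0 .
\]
The next result says that orbits follow a Markov chain.

\begin{thm}\label{thm:chain}
For almost every $\omega$ there is a Markov chain on $\cA$, with path laws $\bfP_a$ and transition probabilities $F(a,a')/\pi(a)$, where $F$ and $\pi$ are covariant and satisfy the following.
\begin{enumerate}
\item $\sum_{a'}F(a,a')=\sum_{a'}F(a',a)=\pi(a)\asymp1$, and $\langle\pi\rangle=1$.
\item $F(a,a')=F(\bar a',\bar a)\le Ce^{-c|x(a)-x(a')|}$.
\item For each $D$ there is $C_D$ such that, for states $a,a'$ within distance $D$, some path from $a$ to $a'$ has at most $C_D$ steps, each with $F\ge1/C_D$.
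\end{enumerate}
There is also a deterministic $\tau\in(0,\infty)$ with the following property. Let the initial condition have a law on $\cM_\omega$ which is absolutely continuous with respect to Liouville measure. On an extension of the probability space there are states $a_n$ and times $t_0<t_1<\cdots$ such that the law of $(a_n)_{n\ge0}$ is absolutely continuous with respect to $\sum_a\bfP_a$ and, almost surely,
\begin{equation}\label{eq:follow}
|q(t_n)-x(a_n)|=R,\qquad t_n/n\to\tau,\qquad t_{n+1}-t_n=O(\log n).
\end{equation}
\end{thm}

Our main result is the quenched invariance principle.

\begin{thm}\label{thm:IP}
There is a deterministic positive definite matrix $\Sigma^2$ such that the following holds for almost every $\omega$. For every initial law on $\cM_\omega$ which is absolutely continuous with respect to Liouville measure, the processes
\[
\bigl(T^{-1/2}q(Tt)\bigr)_{t\ge0}
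\]
converge in distribution in $C([0,\infty),\bR^2)$, as $T\to\infty$, to a centered Brownian motion with covariance $\Sigma^2$.
\end{thm}

If $\bP$ is invariant under a rotation whose angle is not a multiple of $\pi$, then $\Sigma^2$ is necessarily scalar. Periodic arrays are included as a special case. The proof also gives recurrence.

\begin{cor}\label{cor:rec}
For almost every $\omega$, almost every orbit in $\cM_\omega$ satisfies $\liminf_{t\to\infty}|q(t)|<\infty$ and $\limsup_{t\to\infty}|q(t)|=\infty$.
\end{cor}

\section{Proof of Theorem~\ref{thm:well}}\label{sec:well}

Put
\[
\rho(r)=r\fn(r),\qquad g(r)=-\frac{r\fn'}{\fn}=\frac{-rw'}{2w}\cdot\frac{\lambda w}{1+\lambda w},
\]
so that $\rho'=\fn(1-g)$. It suffices to consider $b\ge0$. By conservation of angular momentum, the ray moves inward until $\rho=b$. Its polar angle and its length change at the rates
\begin{equation}\label{eq:rates}
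\frac{b\,|\rd r|}{r\sqrt{\rho^2-b^2}}\qquad\text{and}\qquad\frac{\rho^2\,|\rd r|}{r\sqrt{\rho^2-b^2}} .
\end{equation}
The deflection is $\pi$ minus the total polar angle swept.

\medskip
\noindent{\it The shape of $\rho$.} By \eqref{eq:edge} there are $c_0\in(0,1]$ and $r_2<1$ such that $ww''\ge c_0(w')^2$ and $-rw'/w>6/c_0$ on $[r_2,1)$. Take $\lambda$ so large that $\lambda w(r_2)>c_0/2$. On the part of $[r_2,1)$ where $\lambda w\ge c_0/2$, we have $g>1$. On the terminal interval where $\lambda w\le c_0/2$,
\[
(\log g)'=\frac1r-\frac{w''}{|w'|}+\frac{\lambda|w'|}{1+\lambda w}
\le\frac1r-\frac{|w'|}{w}(c_0-\lambda w)<0 .
\]
Hence $g=1$ at exactly one point $r_0\in(r_2,1)$, and $g'<0$ on $[r_0,1)$. Thus $\rho$ has a nondegenerate strict minimum on $[r_2,1]$ at $r_0$. Set $b_\lambda=\rho(r_0)\in(0,1)$.

Let $M=12/\delta$. Fix $r_1\in(0,r_2)$ with $r|w'|\le w$ on $[0,r_1]$, so that $\rho$ increases there. For large $\lambda$ we have $\rho>M$ on $[r_1,r_2]$. Define $r_M<r_1$ by $\rho(r_M)=M$. Rays with $b>b_\lambda$ turn outside $r_0$, rays with $b<b_\lambda$ cross the core $\{r\le r_M\}$, and rays with $b=b_\lambda$ spiral onto the circle $r=r_0$.

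\medskip
\noindent{\it The case $b>b_\lambda$.} On $r>r_0$, regard $G=g/(1-g)$ as a function of $\rho$. Then $\rd r/r=(1+G)\,\rd\rho/\rho$. The substitution $\rho=b\cosh z$ gives
\[
\theta(b)=-2\int_0^\infty\frac{G(b\cosh z)}{\cosh z}\,\rd z,
\qquad
\theta'(b)=-2\int_0^\infty G'(b\cosh z)\,\rd z .
\]
We have $G'<0$ on $(b_\lambda,1)$ and $G=0$ on $[1,\infty)$. This proves the first half of \eqref{eq:cone}. Near $b_\lambda$, the function $G$ equals $(\rho-b_\lambda)^{-1/2}$ times a smooth positive function of $(\rho-b_\lambda)^{1/2}$. Also $b\cosh z-b_\lambda\asymp d+z^2$ for bounded $z$. So for small $d$,
\begin{equation}\label{eq:integrals}
\theta'\asymp\int_0^1\frac{\rd z}{(d+z^2)^{3/2}}\asymp\frac1d,
\qquad
|\theta''|\le C\int_0^1\frac{\rd z}{(d+z^2)^{5/2}}\le\frac C{d^2}.
\end{equation}
By \eqref{eq:rates}, the length is at most $C\int_0^1(d+z^2)^{-1/2}\rd z\le C\log(3/d)$.

\medskip
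\noindent{\it The case $b<b_\lambda$.} Now $\theta(b)=2\arccos b-\Theta_1(b)-\Theta_2(b)$, where $\Theta_2$ is the angle swept in the core and
\[
\Theta_1(b)=2\int_{r_M}^1\frac{b\,\rd r}{r\sqrt{\rho^2-b^2}},
\qquad
\Theta_1'(b)=2\int_{r_M}^1\frac{\rho^2\,\rd r}{r(\rho^2-b^2)^{3/2}}>0 .
\]
In the coordinate $\fn(0)q$, the metric converges to the Euclidean one in $C^\infty$ on compact sets as $\lambda\to\infty$. The core converges to the disc of radius $M$, whose boundary the rays with $|b|\le1$ cross transversally. Therefore $\Theta_2\to2\arccos(b/M)$ in $C^2([0,1])$, and $\Theta_2'\ge-3/M=-\delta/4$ for large $\lambda$. Since $h\ge\sqrt{1-b^2}+\delta/4$,
\[
\theta'(b)\le-\frac2{\sqrt{1-b^2}}+\frac\delta4\le-\frac2h .
\]
Finally, $\rho^2-b^2\asymp d+(r-r_0)^2$ on $[r_M,1]$. The integrals in \eqref{eq:integrals} again give \eqref{eq:sing}, and the length is bounded as before. Smoothness at $b=0$ follows from smooth dependence on initial conditions. All estimates are locally uniform in $\lambda$.
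\qed

\section{Proof of Theorem~\ref{thm:chain}}\label{sec:chain}

Until Section~\ref{sec:regen} the configuration is fixed, and all bounds are uniform in it.

\subsection{Expansion and distortion}

A \emph{fan} is a family of rays $\gamma_u$, with $u$ in an interval, that leave one disc at length $l=0$ with direction $u$ and impact parameter $b(u)$, where
\[
|b|\le1,\qquad0\le b'\le1,\qquad|b''|\le1 .
\]
At a point $\gamma_u(l)\in Q$ where the ray has direction $\vp$, put
\[
J=\partial_u\gamma_u(l)\cdot e^\perp(\vp),\qquad P=\partial_u\vp,\qquad\Lambda=|J| .
\]
We call $\Lambda$ the \emph{stretch}. If $b$ is the impact parameter of the current line relative to $x$, then
\begin{equation}\label{eq:Jb}
J=\partial_ub+\bigl((q-x)\cdot e(\vp)\bigr)P .
\end{equation}

\begin{lem}\label{lem:fan}
The following hold for every fan, at points of $Q$.
\begin{enumerate}
\item $JP>0$ and $|P|\asymp\Lambda\ge c$. A passage multiplies $\Lambda$ by a factor $\asymp1/d$. For $l\le l'$,
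\[
ce^{c(l'-l)}\le\Lambda(l')/\Lambda(l)\le Ce^{C(l'-l)} .
\]
\item $|\partial_u^2\vp|+|\partial_u^2b|\le C\Lambda^2$, with $b$ taken relative to the previous or the next well.
\item The map $(u,l)\mapsto\gamma_u(l)$ is a local diffeomorphism. As functions of the endpoint,
\[
|\nabla u|=1/\Lambda,\qquad|\nabla l|\le C,\qquad|\nabla\log\Lambda|\le C .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Initially $P=1$ and $J=b'+h\asymp1$. By \eqref{eq:Jb}, a flight of length $z$ and a passage with $k=\theta'(b)$ act on $(J,P)$ by
\[
\begin{pmatrix}1&z\\0&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1+hk&h(2+hk)\\k&1+hk\end{pmatrix}.
\]
By \eqref{eq:cone}, each matrix has, up to an overall sign, nonnegative entries and diagonal entries at least $1$. Thus $JP>0$, and $|J|$ and $|P|$ do not decrease. If $k\ne0$, then $h\ge\delta/4$. So the diagonal entries of the second matrix have modulus $\asymp1+|k|$, and its other entries are $O(1+|k|)$. After a complete flight, $|P|\le2|J|/\delta$. It follows that a passage multiplies $\Lambda$ by a factor $\asymp1+|k|\asymp1/d$, and that $|P|\le C\Lambda$ throughout $Q$.

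For the reverse inequality, fix a small $\ve>0$. A piece of ray of length $L$ whose passages all have $|b|>1-\ve$ is nearly straight, and it stays at distance nearly $1$ or more from all centers. This contradicts the standing assumption. Hence passages with $|b|\le1-\ve$ are separated by bounded lengths. Such a passage has $|k|\ge c$ by Theorem~\ref{thm:well}, so $J/P\le C$ after it. The other passages have $k\ge0$ and increase $J/P$ by at most $2h$. Flights increase $J/P$ by their length. Therefore $J/P\le C$ everywhere in $Q$.

Each complete flight now multiplies $\Lambda$ by at least $1+c$. A passage has length at most $C\log(3/d)$ and multiplies $\Lambda$ by at least $\max(1,c/d)$. This gives the lower exponential bound. The upper one holds because the metric has bounded curvature.

\smallskip
(2) Let $x_0,x_1,\dots$ be the successive wells, $b_i$ the impact parameters, $\vp_i$ the outgoing directions and $\Lambda_i$ the stretches at the exits. Then
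\[
b_{i+1}=b_i+(x_i-x_{i+1})\cdot e^\perp(\vp_i),\qquad\vp_i=\vp_{i-1}+\theta(b_i).
\]
These equations persist for nearby $u$ even at a tangency, since $\theta$ vanishes near $\pm R$. The second derivatives in $u$ solve the linearized recursion with source terms $\theta''(b_i)(\partial_ub_i)^2$ and $O((\partial_u\vp_i)^2)$. Both are $O(\Lambda_i^2)$ by \eqref{eq:sing} and (1).

The propagator from the $i$th exit to the present point has entries of one sign. It maps a vector with both entries of size $\asymp\Lambda_i$, and of one sign, to a vector of size $\asymp\Lambda$. Its norm is therefore $O(\Lambda/\Lambda_i)$. The second derivatives are bounded by $C\Lambda\sum_i\Lambda_i\le C\Lambda^2$.

\smallskip
(3) We have $\partial_l\gamma=e(\vp)$, and $\partial_u\gamma$ has normal component $J$. Its tangential component is constant along the ray, since the rays have unit speed, and is bounded at $l=0$. This gives the local diffeomorphism and the first two estimates. The third follows by differentiating \eqref{eq:Jb} and using (2).
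\end{proof}

By (3), we can \emph{drag} the endpoint of a ray along a path in $Q$, as long as $u$ stays in the parameter interval and $l$ stays positive. Along a path of length $D$, the stretch changes by a factor at most $e^{CD}$, and $u$ changes by at most $De^{CD}/\Lambda$. The length stays bounded, so dragging cannot be stopped by a ray being captured on a circular orbit.

\subsection{Sweeps}

A \emph{sweep} of $y\in\cX$ is a parameter interval of a fan, together with a continuous choice of a point at which each ray enters $D_y$, such that the impact parameter runs monotonically through $[-R,R]$.

Any entry can be extended to a sweep. Indeed, drag the entry point $y+Re(\alpha)$ around the circle. We have $b=R\sin(\alpha-\vp)$, and the ray is entering as long as $\cos(\alpha-\vp)\le0$. In that range
\begin{equation}\label{eq:slide}
J\,\frac{\rd u}{\rd\alpha}=R\cos(\alpha-\vp),
\qquad
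\frac{\rd(\alpha-\vp)}{\rd\alpha}=1-\frac PJR\cos(\alpha-\vp)\ge1 .
\end{equation}
So an arc of angle at most $\pi$ produces a sweep, provided the parameter interval leaves room for a change of size $C/\Lambda$. The length cannot reach $0$, because at $l=0$ the ray is strictly outgoing. On a sweep, $\vp$ varies by at most $\pi$ and the stretch varies by a bounded factor.

\begin{lem}\label{lem:sweep}
\begin{enumerate}
\item Every parameter interval of length $r\le1$ contains a sweep of some well with stretch at most $C/r$.
\item If $|x-y|\le D$, every sweep of $x$ with stretch $\Lambda$ contains a sweep of $y$ with stretch at most $C_D\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $A$ be a large constant; the implied constants below do not depend on it. On the middle ray of the interval, take the last entry into a disc at which the stretch $\Lambda_0$ is below $A/r$. Put $\ve=c_1r\Lambda_0/A\le c_1$, with $c_1$ small.

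If $d\ge\ve$ at this entry, the ray has a next entry, with stretch between $A/r$ and $C\Lambda_0/\ve$. If $d<\ve$, drag the entry point along the circle until $d=\ve$. By \eqref{eq:slide} this takes an arc $O(\ve)$ and changes $u$ by $O(r/A)$. The next entry then has stretch $\asymp\Lambda_0/\ve$. In both cases we have found an entry with stretch $\asymp A/r$. Extending it to a sweep changes $u$ by $O(r/A)$, which keeps $u$ in the interval if $A$ is large.

\smallskip
(2) We may assume $y\ne x$. On the sweep, the incoming direction is a function $\vp(b)$, whose first two derivatives are bounded by Lemma~\ref{lem:fan}. The outgoing direction is $\vp(b)+\theta(b)$. By \eqref{eq:sing}, the outgoing rays with $b\in(b_\lambda,b_\lambda+c)$ form a new fan, whose parameter interval is a half-line $(-\infty,u_1)$.

Start from the point at length $\delta/4$ on its ray with parameter $u_1-A$. Drag this point to $\partial D_y$ along a path in $Q$ of length at most $C_D$ which avoids $\partial D_x$. If the resulting ray is leaving $D_y$, go back to its entry point. Now extend to a sweep. The new parameter has changed by at most $C_D$, so all this is possible with $A=A(D)$. The stretch relative to the new fan is at most $C_D$. On the rays used, the deflection at $x$ is bounded by $C_D$, so $d\ge1/C_D$ there. The stretch relative to the original fan is thus at most $C_D\Lambda$.
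\end{proof}

\subsection{Visits and branches}

Let $N$ be a large integer. A \emph{visit} to $a=(x,\sigma)$ with \emph{coordinates} $(s,u)\in[-3,3]^2$ is the passage through $D_x$ with incoming direction $s+\pi$, outgoing direction $u$, and
\[
\sigma b\in(b_\lambda,1),\qquad\theta(b)=u-s-\sigma(2N+1)\pi .
\]
The visit is \emph{inner} if $(s,u)\in[-1,1]^2$. Reversing a visit to $a$ with coordinates $(s,u)$ gives the visit to $\bar a$ with coordinates $(u,s)$.

Put $\beta=1/\theta'(b)>0$. Then
\begin{equation}\label{eq:db}
\rd b=\beta\,(\rd u-\rd s),
\end{equation}
and the flux is $\beta\,\rd s\,\rd u$. By \eqref{eq:sing}, $\log\beta$ is uniformly Lipschitz in $(s,u)$, and $\beta\to0$ uniformly as $N\to\infty$. For large $N$, the visits with a fixed value of $s$ launch a fan.

A \emph{segment} is a piece of ray from a visit, with coordinates $(s,u)$, to a later visit, with coordinates $(s',u')$. Its length is measured between the two exits. We parametrize segments by $(s,u')$, as is customary for affine-like maps \cite{PY}. Let $I=[-2,2]$ and $\eta=1/100$, and give $I^2$ the maximum norm.

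\begin{lem}\label{lem:branch}
Let $N$ be large. Each segment with all coordinates in $I$ belongs to a unique continuous family of segments between the same states, parametrized by $(s,u')\in I^2$. The functions
\[
u=U(s,u'),\qquad s'=S(s,u')
\]
are $\eta$-Lipschitz. Their first derivatives, the function $\log|\partial_2U|$ and the length $l$ are $C$-Lipschitz. Moreover, $|\partial_2U|\ge ce^{-Cl}$.
\end{lem}

\begin{proof}
Let $b,b'$ be the impact parameters of the two visits, and let $(M_{ij})$ be the derivative of $(b,u)\mapsto(b',s')$. It is a product of the matrices in Lemma~\ref{lem:fan}, which begins and ends with flight matrices having $z\ge\delta/4$. Hence its determinant is $1$, and
\[
\mu_0=1/M_{12},\qquad\mu_1=M_{11}/M_{12},\qquad\mu_2=M_{22}/M_{12}
\]
have modulus at most $4/\delta$. We have
\begin{equation}\label{eq:cross}
\rd u=\mu_0\,\rd b'-\mu_1\,\rd b,\qquad\rd s'=\mu_2\,\rd b'-\mu_0\,\rd b .
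\end{equation}
Insert \eqref{eq:db} at both ends, with coefficients $\beta$ and $\beta'$. The resulting linear system for $(\rd u,\rd s')$ has determinant
\[
\Delta=(1+\mu_1\beta)(1+\mu_2\beta')-\mu_0^2\beta\beta',
\]
which is close to $1$ for large $N$. So $(s,u')$ are local coordinates on segments, the derivatives of $U$ and $S$ are as small as required, and $\partial_2U=\mu_0\beta'/\Delta$. We now fix $N$, after which $\beta\asymp1$.

The length is Lipschitz by the first variation formula. We can therefore continue the given segment along straight lines in $I^2$: its length stays bounded, and $u$ and $s'$ move by at most $4\eta$. This produces the family. It is unique because $I^2$ is connected.

It remains to show that $\log|\mu_0|$, $\mu_1$ and $\mu_2$ have bounded derivatives in the local coordinates $(b,b')$. With $b$ fixed we have a fan, in which $M_{12}=\partial_ub'$ and $M_{22}=\partial_us'$ both have size $\asymp\Lambda$. Lemma~\ref{lem:fan}(2) bounds $\partial_{b'}\log|\mu_0|$ and $\partial_{b'}\mu_2$. Time reversal bounds $\partial_b\log|\mu_0|$ and $\partial_b\mu_1$. Equality of mixed derivatives in \eqref{eq:cross} gives $\partial_{b'}\mu_1=-\partial_b\mu_0$ and $\partial_b\mu_2=-\partial_{b'}\mu_0$. Finally, $|\partial_2U|\asymp1/\Lambda\ge ce^{-Cl}$.
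\end{proof}

We call these families \emph{branches}. Before organizing them, we show that inner visits are frequent.

\begin{lem}\label{lem:return}
\begin{enumerate}
\item If $a,a'$ are within distance $D$, a segment of length at most $C_D$ leads from an inner visit to $a$ to an inner visit to $a'$.
\item In a fan with a parameter interval of length $1$, the rays that make no inner visit in the length interval $(0,l]$ have parameter measure at most $Ce^{-cl}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove a claim. \emph{Given a sweep of $x$ and a state $a'$ within distance $D$ of $x$, some ray of the sweep visits $a'$ with coordinates in $[-\frac12,\frac12]^2$, within a further length $C_D$.}

Consider the fan launched by the visits to $\bar a'$ with coordinates $(0,u)$, $|u|\le\frac12$. By Lemma~\ref{lem:sweep}(1) it sweeps some well with bounded stretch, hence at bounded distance. By Lemma~\ref{lem:sweep}(2) it sweeps $x$ within length $C_D$. Reverse these rays. For each $b\in[-1,1]$ we obtain a ray that leaves $D_x$ with impact parameter $b$, in some direction $\vp_2(b)$, and ends with a visit of the required kind. Let $\vp_1(b)$ be the incoming direction in the given sweep. Both functions are continuous and vary by at most $\pi$. Since $\theta$ maps $(b_\lambda,1)$ onto $(-\infty,0)$, there is a $b$ with
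\[
\vp_1(b)+\theta(b)=\vp_2(b)\pmod{2\pi}\qquad\text{and}\qquad|\theta(b)|\le C .
\]
The two rays are joined by a passage of bounded length. This proves the claim.

For (1), apply the claim to the sweep given by Lemma~\ref{lem:sweep}(1) in the fan of visits to $a$ with coordinates $(0,u)$, $|u|\le\frac12$.

For (2), take a parameter interval of length $r\le1$. Apply Lemma~\ref{lem:sweep}(1) to its middle third, and then the claim, with $a'$ at the swept well. We find a visit with coordinates in $[-\frac12,\frac12]^2$, entered with stretch at most $C/r$. By \eqref{eq:slide} and Lemma~\ref{lem:fan}(3), it remains an inner visit when the parameter moves by $cr$. It occurs before length $C(1+\log\frac1r)$.

Fix an integer $p\ge2/c$. Every $p$-adic subinterval of generation $k$ then has a child all of whose rays make an inner visit before length $C(k+1)$. The rays with no inner visit before length $Ck$ therefore have measure at most $(1-1/p)^k$.
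\end{proof}

Rays with a passage at $|b|=b_\lambda$ form a null set. Applying (2) to fans with constant $b$, and using the invariance of Liouville measure, we see that almost every ray in $\cM_\omega$ makes infinitely many inner visits in the future.

\subsection{A coding that respects time reversal}

Suppose the branch $v$ ends at the state where $v'$ begins, and that the ranges of $U$ and $S$ lie in $I$ for both. The junction equations
\[
s'=S_v(s,u'),\qquad u'=U_{v'}(s',u'')
\]
have a unique solution for each $(s,u'')\in I^2$, by contraction. This defines a branch $vv'$, with
\begin{equation}\label{eq:ranges}
U_{vv'}(I^2)\subset U_v(I^2),\qquad S_{vv'}(I^2)\subset S_{v'}(I^2).
\end{equation}
Conversely, cut a segment at some intermediate visits, and suppose all the visits involved have coordinates in $[-\frac32,\frac32]^2$. Ranges have diameter at most $4\eta$, so the branches of the pieces can be multiplied. By uniqueness, their product is the branch of the whole segment.

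A branch is \emph{admissible} if both $U(I^2)$ and $S(I^2)$ meet $[-1,1]$. A \emph{letter} is an admissible branch which is not a product of two or more admissible branches. Every segment has length at least $\delta/2$, so every admissible branch is a product of letters. A \emph{word} $v=v_1\cdots v_n$ is a sequence of consecutive letters. We write $|v|=n$, and we also regard $v$ as a branch. Time reversal $v\mapsto\bar v$ preserves all these notions.

Let $\Gamma(v)$ be the set of initial visits of those segments of $v$ for which $(s,u')\in[-1,1]^2$.

\begin{lem}\label{lem:disjoint}
For distinct words with the same number of letters, the sets $\Gamma(v)$ are disjoint.
\end{lem}

\begin{proof}
Suppose one ray realizes both $v_1\cdots v_n$ and $v'_1\cdots v'_n$ in this way, with the $i$th letters ending at lengths $l_i$ and $l'_i$. All the visits involved have coordinates of modulus at most $1+4\eta$. A branch is determined by one segment, so there is a first $j$ with $l_j\ne l_j'$. Say $l_j<l'_j$, and let $k\le n$ be maximal with $l_k<l'_j$. Then
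\[
v'_j=v_j\cdots v_k\,z,
\]
where $z$ is the branch of the segment from $l_k$ to $l'_j$.

By \eqref{eq:ranges}, the range of $S_z$ meets $[-1,1]$. If $k=n$, the range of $U_z$ meets $[-1,1]$ by the definition of $\Gamma(v)$. If $k<n$, then $z$ is $v_{k+1}$ or a left factor of it, and \eqref{eq:ranges} gives the same conclusion. So $z$ is admissible, and $v'_j$ is not a letter. This is a contradiction.
\end{proof}

In the parameters $(s,u')$, the flux on a branch $v$ has density $\beta(s,U_v)|\partial_2U_v|$. Let $W(v)$ be its value at $(0,0)$. Invariance of the flux gives
\[
W(\bar v)=W(v).
\]
By Lemma~\ref{lem:branch}, the fluxes of the whole branch and of $\Gamma(v)$ are both $\asymp W(v)$.

Consecutive inner visits delimit an admissible branch. Fix a factorization of each admissible branch into letters. This assigns an infinite word to almost every inner visit, and
\begin{equation}\label{eq:cyl}
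\text{flux}\{\text{inner visits whose word begins with }v\}\le CW(v).
\end{equation}
For a letter $v$, let $l(v)$ be the maximal length of its segments. For a word, put $l(v)=\sum_il(v_i)$. Summing over words that begin at a given state, we have
\begin{equation}\label{eq:sums}
\sum_{|v|=n}W(v)\asymp1\quad(n\ge1),\qquad\sum_{|v|=1}W(v)e^{cl(v)}\le C .
\end{equation}
In the first relation, the upper bound comes from Lemma~\ref{lem:disjoint} and the lower bound from \eqref{eq:cyl}. For the second, let $v$ be a letter. Its segments starting in $\Gamma(v)$ contain no intermediate inner visit, since by \eqref{eq:ranges} such a visit would split $v$ into two admissible branches. Their lengths are at least $l(v)-C$. Lemmas~\ref{lem:return}(2) and~\ref{lem:disjoint} now give $\sum_{l(v)>l}W(v)\le Ce^{-cl}$.

The weights have exponentially decaying memory. Put $W(\emptyset)=1$ and, for $n\ge2$,
\[
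\Phi(v_1\cdots v_n)=\log\frac{W(v_1\cdots v_n)\,W(v_2\cdots v_{n-1})}{W(v_1\cdots v_{n-1})\,W(v_2\cdots v_n)} .
\]

\begin{lem}\label{lem:memory}
We have $|\Phi(v_1\cdots v_n)|\le c_n$, where $c_n=C2^{-n/2}$.
\end{lem}

\begin{proof}
Take the segment of the word with parameters $(0,0)$. Let $(s_i,u_i)$, $0\le i\le n$, be the coordinates at the ends of its letters. Then $s_0=u_n=0$ and
\[
u_{i-1}=U_i(s_{i-1},u_i),\qquad s_i=S_i(s_{i-1},u_i).
\]
Let $\kappa_i=\rd s_i/\rd u_i$ at fixed $s_0$. The chain rule gives $\kappa_0=0$,
\[
\kappa_i=\partial_2S_i+\frac{\kappa_{i-1}\,\partial_1S_i\,\partial_2U_i}{1-\kappa_{i-1}\partial_1U_i},
\qquad
\log W(v)=\log\beta(0,u_0)+\sum_{i=1}^n\log\frac{|\partial_2U_i|}{1-\kappa_{i-1}\partial_1U_i}.
\]
Here $|\kappa_i|\le2\eta$, and the recursion contracts differences in $\kappa$ by at least the factor $\eta$. By Lemma~\ref{lem:branch}, both $\kappa_i$ and the $i$th summand are uniformly Lipschitz functions of $(s_{i-1},u_i,\kappa_{i-1})$.

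Since $U_i$ and $S_i$ are $\eta$-Lipschitz, deleting the last letter changes $(s_i,u_i,\kappa_i)$ by $O(2^{-(n-i)})$. Deleting the first letter changes it by $O(2^{-i})$. In the four logarithms making up $\Phi$, pair the $\beta$ terms and the summands with $i\le n/2$ between words that differ by the last letter. Pair the other summands between words that differ by the first letter. Summation gives the bound for $n\ge3$. For $n=2$ one $\beta$ term is left unpaired, and it is bounded.
\end{proof}

\subsection{Regeneration}\label{sec:regen}

Telescoping gives
\[
\log W(v_1\cdots v_n)=\sum_i\log W(v_i)+\sum_{i<j}\Phi(v_i\cdots v_j).
\]
Put $\gamma=\sum_{k\ge2}c_k$ and $f_{ij}=\exp\bigl(\Phi(v_i\cdots v_j)+c_{j-i+1}\bigr)-1\ge0$. Define
\[
\widehat W(v)=\prod_ie^{-\gamma}W(v_i)\prod_{i<j}(1+f_{ij}).
\]
Since $\sum_{i<j}c_{j-i+1}=n\gamma+O(1)$, we have $\widehat W\asymp W$ uniformly in the word. Next define
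\[
K(v)=\prod_ie^{-\gamma}W(v_i)\sum_{\cI}\prod_{[i,j]\in\cI}f_{ij},
\]
where $\cI$ runs over the families of intervals $[i,j]$, $1\le i<j\le n$, that cover the real interval $(1,n)$. For a letter this means $K(v)=e^{-\gamma}W(v)$. Expanding the product in $\widehat W$ and cutting at the uncovered gaps yields
\begin{equation}\label{eq:renewal}
\widehat W(v)=\sum_{k\ge1}\ \sum_{v=B_1\cdots B_k}K(B_1)\cdots K(B_k).
\end{equation}
We call the subwords $B_i$ \emph{blocks}. Note that $K\ge0$ and $K(\bar v)=K(v)$.

\begin{lem}\label{lem:tail}
Summing over all blocks that begin at a given state, $\sum_BK(B)e^{cl(B)}\le C$.
\end{lem}

\begin{proof}
Select the intervals $[i,j]$ independently, with probabilities $f_{ij}/(1+f_{ij})$. Then $K(v)/\widehat W(v)$ is the probability that $(1,n)$ is covered. It can only increase if we select every interval with $1\le i<j<\infty$ with probability $1-e^{-2c_{j-i+1}}$.

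In this larger model, let $Y_i$ be the length of the longest selected interval that starts at $i$, or $0$ if there is none. The $Y_i$ are i.i.d., have an exponential tail, and vanish with positive probability. Put $O_0=0$ and $O_i=\max(O_{i-1}-1,Y_i)$. Coverage means that $O_i\ge1$ for all $1\le i<n$. For small $\ve>0$, the conditional mean of $e^{\ve O_i}$ is at most $e^{-\ve}e^{\ve O_{i-1}}+C$. So the returns of $O_i$ to some finite set have an exponential tail, and from that set $0$ is reached in boundedly many steps with positive probability. The coverage probability is therefore at most $Ce^{-cn}$.

Together with \eqref{eq:sums} and $K(v)\le C^n\prod_iW(v_i)$, this gives
\[
\sum_{|B|=n}K(B)\le Ce^{-cn},\qquad\sum_{|B|=n}K(B)e^{cl(B)}\le C^n .
\]
H\"older's inequality, with a small weight on the second bound, proves the lemma for a smaller $c$.
\end{proof}

Let $K_n(a,a')$ be the sum of $K(B)$ over blocks of $n$ letters from $a$ to $a'$, and let $K=\sum_nK_n$. This kernel is covariant, and $K(a,a')=K(\bar a',\bar a)$. Its row and column sums are bounded. By mass transport it acts boundedly on covariant functions with the norm $\langle f^2\rangle^{1/2}$.

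Let $Z_n(a)$ be the sum of $\widehat W(v)$ over words of $n$ letters that begin at $a$, with $Z_0=1$. By \eqref{eq:sums} and \eqref{eq:renewal},
\[
Z_n\asymp1,\qquad Z_n=\sum_{k=1}^nK_kZ_{n-k}\quad(n\ge1).
\]
By Lemma~\ref{lem:tail}, the averages $H_m=m^{-1}\sum_{n<m}Z_n$ satisfy $KH_m-H_m=O(1/m)$ uniformly. A weak limit point is a covariant function $H\asymp1$ with $KH=H$ at all states, for almost every $\omega$.

Define $\bfP_a$ as the law of a sequence of blocks chosen as follows. From the state $a$, choose a block $B$, ending at $a'$ say, with probability $K(B)H(a')/H(a)$. Then continue from $a'$. The endpoints $a_0,a_1,\dots$ form a Markov chain. Put
\[
\pi(a)=H(a)H(\bar a),\qquad F(a,a')=H(\bar a)K(a,a')H(a'),
\]
and normalize $H$ so that $\langle\pi\rangle=1$.

\subsection{Proof of the theorem}

Properties (1) and (2) follow from $KH=H$, the symmetry of $K$, and Lemma~\ref{lem:tail}. For (3), factor the branch given by Lemma~\ref{lem:return}(1) into letters. There are at most $C_D$ of them, each of length at most $C_D$. By Lemma~\ref{lem:branch}, each has $K(v)=e^{-\gamma}W(v)\ge1/C_D$.

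By \eqref{eq:renewal}, the $\bfP_a$-probability that the infinite word begins with a given word $v$ from $a$ to $a'$ is at least
\[
\widehat W(v)H(a')/H(a)\ge cW(v).
\]
Compare this with \eqref{eq:cyl}. The image of the flux under the coding is at most $C$ times the law of the word under $\bfP_a$, first on cylinders and hence on all Borel sets.

Now take an absolutely continuous initial law. Its first inner visit has a law absolutely continuous with respect to the flux. Given the word of this visit, cut it into blocks at random, using the conditional law under $\bfP_a$. The resulting block sequence has a law absolutely continuous with respect to $\sum_a\bfP_a$. Let $a_n$ be its endpoints, and let $t_n$ be the physical exit times of the corresponding visits.

The first relation in \eqref{eq:follow} is immediate. The third follows from $t_{n+1}-t_n\le Cl(B_{n+1})$, Lemma~\ref{lem:tail} and the Borel--Cantelli lemma.

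For the second, consider the configuration seen from $a_n$, together with the sign of $a_n$ and the subsequent blocks. By (1) and mass transport, this process is stationary when started from the probability $f\mapsto\langle\pi f\rangle$. By (3), an invariant set of the underlying Markov chain does not depend on the state from which $\omega$ is viewed. It is thus translation invariant and trivial, so the process is ergodic.

The duration of a block $B$ is a continuous function of its parameters $(s,u')$, with values in $[c,Cl(B)]$. The $m$ preceding and $m$ following blocks determine these parameters up to $O(2^{-m})$. So $t_{n+1}-t_n$ lies between two stationary functions of these $2m+1$ blocks, namely the infimum and the supremum over compatible parameters. Their difference tends to $0$ in $L^1$ as $m\to\infty$, by dominated convergence. The ergodic theorem, applied to both, gives $t_n/n\to\tau$ with a deterministic $\tau\in(0,\infty)$.
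\qed

\section{Proofs of Theorem~\ref{thm:IP} and Corollary~\ref{cor:rec}}\label{sec:IP}

From here on we use only the statement of Theorem~\ref{thm:chain} and the ergodicity just noted.

\subsection{The corrector}

For a covariant function of two states, write $[G]=\langle\sum_{a'}F(a,a')G(a,a')\rangle$. Mass transport and Theorem~\ref{thm:chain}(1)--(2) give
\begin{equation}\label{eq:sym}
[f(a)]=[f(a')],\qquad[G(a,a')]=[G(\bar a',\bar a)] .
\end{equation}
Let $\cH$ be the space of covariant functions $g$ satisfying $g(a,a'')=g(a,a')+g(a',a'')$ and $\|g\|^2=[g^2]<\infty$. Summing along the paths of Theorem~\ref{thm:chain}(3) gives
\begin{equation}\label{eq:local}
\Bigl\langle\sum_{a':\,|x(a')-x(a)|\le D}g(a,a')^2\Bigr\rangle\le C_D\|g\|^2 .
\end{equation}
In particular, $\cH$ is a Hilbert space. Let $\cG\subset\cH$ be the closure of the gradients $\nabla f(a,a')=f(a')-f(a)$ of bounded covariant functions. Define
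\[
\cE(f,g)=-[f(a)g(a,a')] .
\]

\begin{lem}\label{lem:sector}
We have $\cE(f,\nabla f)=\frac12\|\nabla f\|^2$ and $|\cE(f,g)|\le C\|\nabla f\|\,\|g\|$ for all $g\in\cH$.
\end{lem}

\begin{proof}
The identity follows from the first relation in \eqref{eq:sym}. For the bound, put $\bar f(a)=f(\bar a)$ and $j(a)=g(a,\bar a)$. Then
\[
g(\bar a',\bar a)=-g(a,a')-j(a')+j(a).
\]
Using the second relation in \eqref{eq:sym} and then the first, we obtain
\[
2[f(a)g]=\bigl[(f(a)-\bar f(a'))\,g\bigr]+\bigl[j(a)\,\nabla\bar f\,\bigr].
\]
By \eqref{eq:local}, $[(f-\bar f)^2]\le C\|\nabla f\|^2$ and $[j^2]\le C\|g\|^2$. By \eqref{eq:sym}, $\|\nabla\bar f\|=\|\nabla f\|$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Thus $\cE$ extends to a bounded form on $\cG\times\cH$ which is coercive on $\cG$. The components of $X(a,a')=x(a')-x(a)$ lie in $\cH$. By the Lax--Milgram theorem there is $\chi\in\cG^2$ such that $\Psi=X+\chi$ satisfies $\cE(f,\Psi)=0$ for all $f$. That is, almost surely,
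\begin{equation}\label{eq:harmonic}
\sum_{a'}F(a,a')\Psi(a,a')=0\qquad\text{for all }a .
\end{equation}

\begin{lem}\label{lem:sublinear}
Almost surely, for every state $a_0$, we have $\max_{|x(a)|\le r}|\chi(a_0,a)|=o(r)$ as $r\to\infty$.
\end{lem}

\begin{proof}
Fix a small $\ve>0$ with $1/\ve$ an integer. Choose a bounded covariant $f$ with $\|\chi-\nabla f\|\le\ve^2$, and put $\psi(a)=\chi(a_0,a)-f(a)$. Let $G(q)$ be the oscillation of $\psi$ over the states within distance $L+3$ of $q$. This is a stationary field, and $\bE G^2\le C\ve^4$ by \eqref{eq:local}. By the ergodic theorem, for large $r$,
\begin{equation}\label{eq:energy}
\int_{[-4r,4r]^2}G^2\le C\ve^4r^2 .
\end{equation}
Every point is within $L+1$ of a center. Extend $\psi$ to the plane by evaluating it at a nearest state. If $|q-q'|\le1$, then $|\psi(q)-\psi(q')|$ is at most the infimum of $G$ on the unit disc about $q$. In particular, \eqref{eq:energy} gives the crude bound $|\chi(a_0,a)|=O(1+|x(a)|^2)$.

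Cut $[-3r,3r]^2$ into horizontal bands of height $\ve r$. By averaging, each band contains a horizontal segment across the square along which $\int G^2\le C\ve^3r$, and on whose $2r^{1/4}$-neighborhood $\int G^2\le Cr^{5/4}$. Choose vertical segments in the same way. Along each segment $\int G\le C\ve r$. Any two points of the resulting grid are joined by at most three segments, so $\psi$ oscillates by at most $C\ve r$ on the grid. Within distance $r^{1/4}$ of the grid, each unit step changes $\psi$ by at most $Cr^{5/8}$. Hence there is a vector $z_r$ such that
\begin{equation}\label{eq:grid}
|\chi(a_0,a)-z_r|\le C\ve r+o(r)\quad\text{for all $a$ within $r^{1/4}$ of the grid.}
\end{equation}

A state $a$ with $|x(a)|\le r$ lies in a cell of the grid with sides at most $2\ve r$. Start the chain at $a$ and let $\zeta$ be its exit time from the cell. The function $y(a)=\bfE_a\zeta$, extended by zero outside the cell, is finite by irreducibility. Since $\pi$ is stationary,
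\[
\tfrac12\sum_{a,a'}F(a,a')\bigl(y(a')-y(a)\bigr)^2=\sum_a\pi(a)y(a)\le Cr^2\max y .
\]
The maximum point of $y$ is joined to the outside by a simple path of $O(r)$ steps with $F\ge c$. So the left side is at least $c(\max y)^2/r$, and $\bfE_a\zeta\le Cr^3$.

By \eqref{eq:harmonic} and optional stopping,
\[
\chi(a_0,a)=\bfE_a\chi(a_0,a_\zeta)+\bfE_a\bigl(x(a_\zeta)-x(a)\bigr).
\]
The probability of a jump longer than $k$ up to time $\zeta$ is at most $Cr^3e^{-ck}$. By the crude bound, exit jumps longer than $r^{1/4}$ contribute $o(1)$. Otherwise \eqref{eq:grid} applies to $a_\zeta$, and $|x(a_\zeta)-x(a)|\le C\ve r$. Thus $|\chi(a_0,a)-z_r|\le C\ve r+o(r)$ for all $a$ with $|x(a)|\le r$. Taking $a=a_0$ bounds $z_r$ in the same way. Now let $\ve\to0$.
\end{proof}

\subsection{Proofs of the results}

Under $\bfP_a$, the process $M_n=\Psi(a_0,a_n)$ is a martingale, by \eqref{eq:harmonic}. Apply the ergodic theorem to the configuration seen from the chain. For almost every $\omega$ and every $a$, the averaged conditional covariances of the increments converge almost surely to $\Sigma_0^2=[\Psi\otimes\Psi]$. The same argument, applied to $|\Psi|^21_{\{|\Psi|>k\}}$ with $k\to\infty$, gives the conditional Lindeberg condition. These are the hypotheses of the martingale invariance principle \cite{Helland}. Hence $n^{-1/2}M_{\lfloor nt\rfloor}$ converges to Brownian motion with covariance $\Sigma_0^2$.

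By Lemma~\ref{lem:sublinear}, for every $\ve>0$,
\[
\max_{k\le n}|x(a_k)-M_k|\le\ve\max_{k\le n}|M_k|+C(\omega,a_0,\ve).
\]
So $n^{-1/2}x(a_{\lfloor nt\rfloor})$ has the same limit.

Suppose $\xi\cdot\Sigma_0^2\xi=0$ for some $\xi\ne0$. Then $\xi\cdot\Psi$ vanishes identically by \eqref{eq:local}, so $\xi\cdot\chi=-\xi\cdot X$. This contradicts Lemma~\ref{lem:sublinear}. Thus $\Sigma_0^2$ is positive definite.

The convergence holds from every starting state. By the Markov property, it holds after conditioning on any finite initial path. Approximating densities in $L^1$ by functions of finitely many steps, we see that it holds under every probability law absolutely continuous with respect to $\sum_a\bfP_a$.

Apply this to the sequence $(a_n)$ of Theorem~\ref{thm:chain}. The speed of the particle is bounded, so \eqref{eq:follow} gives $|q(t)-x(a_n)|=O(\log n)$ for $t\in[t_n,t_{n+1}]$. Since $t_n/n\to\tau$, a time change proves Theorem~\ref{thm:IP}, with
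\[
\Sigma^2=\Sigma_0^2/\tau .
\]

For Corollary~\ref{cor:rec} we use the theorem of Conze and Schmidt \cite{Conze,Schmidt}: if the partial sums $S_n$ of a stationary ergodic sequence in $\bR^2$ are such that $S_n/\sqrt n$ converges in law to a centered Gaussian, then $\liminf|S_n|=0$ almost surely. This applies to $x(a_n)-x(a_0)$ under the stationary law. The centers are separated, so the chain returns to its initial well infinitely often. Being irreducible on an infinite set, it is also unbounded. Theorem~\ref{thm:chain}, with an initial law equivalent to Liouville measure on $\cM_\omega$, transfers both properties to the particle.
\qed

\end{document}
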